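\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\sP}{\mathsf P}
\newcommand{\sK}{\mathsf K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\w}{\mathrm w}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[RWRE beyond the KPZ crossover]{Random walks in space-time random environments beyond the KPZ crossover}
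\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At time $n$ and distance $n^{3/4}$, the quenched law of a random walk in an iid space-time environment is described by the multiplicative stochastic heat equation. We show that this approximation has a polynomial rate and persists over polynomially long times, and we identify the fluctuations past the crossover. For every nondegenerate weight law of mean $1/2$, the logarithmic tail probabilities at distance $n^a$ converge to the directed landscape, in finite-dimensional distributions, when $3/4<a<9/11$. They have Tracy--Widom GUE fluctuations when $3/4<a<15/17$. For Beta weights the latter holds in the whole moderate deviation range beyond the crossover.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The one-dimensional Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ} is solved by taking the logarithm of the stochastic heat equation
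\begin{equation}\label{she}\tag{SHE}
\partial_t\cU=\tfrac12\partial_x^2\cU+\gamma\,\cU\xi ,
\end{equation}
where $\xi$ is a space-time white noise. We write $\cU(s,x;t,y)$ for the fundamental solution and $\cU(s,x;t,\phi)=\int\cU(s,x;t,y)\phi(y)dy$. At large times, $\log\cU$ rescales to the directed landscape $\mathcal L$ of \cite{DOV}; see \cite{Wu}. The variable $\mathcal L(x,s;y,t)$ has the law of $(t-s)^{1/3}\chi-(y-x)^2/(t-s)$, where $\chi$ has the Tracy--Widom GUE distribution $F_{\rm GUE}$.

Let $\omega_{r,z}\in[0,1]$ be iid with law $\nu$, of mean $1/2$ and variance $\sigma^2\in(0,1/4)$. Nothing else is assumed, so $\nu$ may have atoms at $0$ and $1$. A walker $R$ located at $z$ at time $r$ steps to $z+1$ with probability $\omega_{r,z}$, and to $z-1$ otherwise. Lattice points $(r,z)$ always have $r+z$ even, and $\sP^\omega_{r,z}$, $\mathsf E^\omega_{r,z}$ refer to the quenched walk started from $(r,z)$. Set
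\[
\gamma^2=\frac{8\sigma^2}{1-4\sigma^2},\qquad \alpha=\gamma^{-2},
\]
so that $\mathrm{Beta}(\alpha,\alpha)$ has the same mean and variance as $\nu$.

Given $N\ge1$, put $\theta=N^{-1/4}$ and assign to $(r,z)$ the macroscopic coordinates $(s,x)=(r/N,(z-\theta r)/\sqrt N)$. For $t\ge s$ in $N^{-1}\Z$, the \textbf{quenched density field} is
\begin{equation}\label{field}
\mathscr U_N(s,x;t,\phi)=\mathsf E^\omega_{r,z}\bigg[\frac{e^{\theta(R(Nt)-z)}}{(\cosh\theta)^{N(t-s)}}\,\phi\Big(\frac{R(Nt)-\theta Nt}{\sqrt N}\Big)\bigg].
\end{equation}
The main theorem of Das, Drillick and Parekh \cite{DDP} says that on a fixed time interval $\mathscr U_N(0,0;t,\cdot)$ converges in law to $\cU(0,0;t,\cdot)$ as a distribution-valued process. This describes the walk at time $n$ and distance of order $n^{3/4}$. They conjectured that every exponent $a>3/4$ gives the directed landscape. Distance $n^a$ corresponds to the macroscopic time $n^{4a-3}$, so the conjecture concerns times that grow like a power of $N$. Our first result reaches such times.

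\begin{thm}[Long-time approximation by the SHE]\label{t:she}
Fix $m\in\mathbb N$ and $M,\e>0$. There are constants $C,J$ with the following property. For $1\le i\le m$, let $(s_i,x_i)$ be macroscopic coordinates of lattice points, let $t_i\in N^{-1}\Z$ satisfy $0\le s_i<t_i\le T\le N$, and let $\phi_i>0$ have an $M$-Lipschitz logarithm. Then for all smooth $\Phi:\R^m\to\R$,
\begin{multline*}
\Big|\E\,\Phi\big((\log\mathscr U_N(s_i,x_i;t_i,\phi_i))_{i\le m}\big)-\E\,\Phi\big((\log\cU(s_i,x_i;t_i,\phi_i))_{i\le m}\big)\Big|\\
\le C(1+T)N^{-1/4+\e}\max_{1\le j\le J}\|D^j\Phi\|_\infty+CN^{-1}\|\Phi\|_\infty .
\end{multline*}
\end{thm}

Every $\phi\in C_c^\infty(\R)$ is a difference of two such test functions. For bounded $T$ we therefore recover the finite-dimensional convergence in \cite[Theorem 1.1]{DDP}, now with a rate and jointly in the starting points.

Our other results concern the \textbf{quenched tail field} $\sK_{s,t}(u,v)=\sP^\omega_{s,u}(R(t)\ge v)$. For a velocity $\lambda$ and a time $n$, define
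\begin{equation}\label{tauI}
\tau=\Big(\frac{\gamma^4n\lambda^4}{2}\Big)^{1/3},\qquad
I(\lambda)=\sup_{v>0}\Big\{\frac{1-\lambda}2\Psi(v)+\frac{1+\lambda}2\Psi(v+2\alpha)-\Psi(v+\alpha)\Big\},
\end{equation}
where $\Psi=\Gamma'/\Gamma$. As $\lambda\to0$ we have $I(\lambda)=\bar I(\lambda)+O(\lambda^8)$, with
\begin{equation}\label{Ibar}
\bar I(\lambda)=\frac{\lambda^2}2+\frac{2+\gamma^4}{24}\lambda^4+\Big(\frac1{30}+\frac{\gamma^4}{24}-\frac{\gamma^8}{80}\Big)\lambda^6 .
\end{equation}

\begin{thm}[Tracy--Widom fluctuations]\label{t:tw}
Let $x=x_n\equiv n\pmod 2$ satisfy $n^{-3/4}x\to\infty$, and put $\lambda=x/n$. Suppose that $x\le n^{15/17-\delta}$ for some $\delta>0$. Then
\[
\frac{\log\sK_{0,n}(0,x)+nI(\lambda)+\log(1/\lambda)}{\tau}\stackrel{d}{\longrightarrow}\chi .
\]
If the first $k\ge2$ moments of $\nu$ agree with those of $\mathrm{Beta}(\alpha,\alpha)$, then $15/17$ may be replaced by $1-2/(9k-1)$. This gives $12/13$ for every $\nu$ symmetric about $1/2$. If $\nu=\mathrm{Beta}(\alpha,\alpha)$, it suffices that $x=o(n)$.
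\end{thm}

\begin{thm}[Directed landscape limit]\label{t:dl}
Fix $a\in(3/4,9/11)$ and put $\lambda=n^{a-1}$. Let $z_n(x,s)$ be a lattice site at time $\lfloor ns\rfloor$ closest to $\lambda\lfloor ns\rfloor+\sqrt{2n\tau}\,x$. For $0\le s<t$ define
\begin{multline*}
\mathcal L_n(x,s;y,t)=\frac1\tau\Big[\log\sK_{\lfloor ns\rfloor,\lfloor nt\rfloor}\big(z_n(x,s),z_n(y,t)\big)\\
+n(t-s)\Big(\frac{\lambda^2}2+\frac{2+\gamma^4}{24}\lambda^4\Big)+\lambda\sqrt{2n\tau}\,(y-x)\Big].
\end{multline*}
Then $\mathcal L_n\to\mathcal L$ in the sense of finite-dimensional distributions.
\end{thm}

\begin{rk}
These theorems prove only part of the conjecture of \cite{DDP}. For a general law $\nu$, the landscape limit remains open for $a\ge9/11$ and the one-point limit remains open for $a\ge15/17$. At $a=15/17$, our bound on the effect of the third moment of $\nu$ reaches the order of $\tau$. We expect that the centering must then depend on this moment, but we do not prove it.
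\end{rk}

We now compare with earlier work. The crossover at $n^{3/4}$ was predicted in \cite{LDT,BLD}. The theorem of \cite{DDP} was extended to general stochastic flows in \cite{Par}, where the regime past the crossover is listed as an open problem. The Gaussian regime below the crossover is treated in \cite{DP}.

For the Beta walk, Tracy--Widom limits were proved in \cite{BC,Kor,OPR} at sufficiently large velocities, namely when the saddle point of the exact formula is smaller than $1/2$. In our regime the saddle point tends to infinity, and \cite{OPR} points out the obstruction to deforming the contours that far. A continuum analogue, sticky Brownian motion, is analysed in \cite{BR}. For non-integrable weights, \cite{OPR} treats weak disorder that depends on $n$, and \cite{GRSZ} treats directions close to the boundary of the light cone. To our knowledge, Theorem \ref{t:tw} is new even for Beta weights.

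The closest antecedents of our method are the Lindeberg arguments for directed polymers of Krishnan and Quastel \cite{KQ} and Ransford \cite{Ran}. Ransford proved Tracy--Widom fluctuations at inverse temperature $n^{-b}$ for $1/5<b<1/4$, and conjectured that his argument should extend to $b>2/17$. The velocity $\lambda$ plays the role of the inverse temperature here, so $15/17$ is the counterpart of that conjectured threshold.

\subsection{Extrema of sticky random walks}
The maximum of $M$ walkers in a common environment was identified in \cite{DDP} at times of order $(\log M)^2$, and Tracy--Widom fluctuations were predicted at shorter times. We confirm this down to times $(\log M)^{17/13+\e}$.

\begin{cor}\label{c:max}
Fix $b\in(1/2,13/17)$ and let $M=\lfloor\exp(n^b)\rfloor$. Let $\lambda\sim\sqrt{2n^{b-1}}$ solve $n\bar I(\lambda)=\log M$. If $R^1,\dots,R^M$ start from $0$ and are independent given $\omega$, then under the annealed law
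\[
\frac\lambda\tau\Big(\max_{i\le M}R^i(n)-n\lambda\Big)\stackrel d\longrightarrow\chi .
\]
\end{cor}

\subsection{Main ideas of the proof}
For Theorem \ref{t:tw} we interpolate between $\nu$ and the Beta law. This requires a sharp bound on the influence of a single weight. As in \cite{Ran}, influences are first estimated on a time strip of length about $\lambda^{-4}$, where the tail field is concentrated. We then pass from the strip to the whole time interval by repeated doubling. Each doubling changes the relevant slope by at most $\lambda^{3/2}$, and the estimate loses nothing, however long the interval is.

For the Beta walk we replace the contour in the Fredholm determinant of \cite{BC} by a smooth cutoff. The determinant does not depend on the cutoff. This follows from a computation modelled on the gauge invariance of determinants of $\db$-operators, and it allows large contours.

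For Theorem \ref{t:she} we replace the SHE by the walk one time block at a time, matching joint moments on each block. The moments of the SHE have kinks on the diagonals. These kinks balance the stickiness of the walkers exactly when $\gamma^2=8\sigma^2/(1-4\sigma^2)$, which is a quantitative form of the Tanaka formula argument in \cite{DDP}.

\subsection*{Organization}
Section \ref{s:mom} contains moment bounds. Section \ref{s:comp} compares two weight laws, and Section \ref{s:beta} treats the Beta walk. Theorem \ref{t:she} is proved in Section \ref{s:she}, and the remaining results in Section \ref{s:tail}.

\subsection*{Notations and conventions}
Constants $C,c>0$ change from line to line. They depend on $\nu$ only through $\sigma^2$. We write $\|\cdot\|_k$ for the $L^k$ norm over the environment. An event holds \emph{with overwhelming probability} if its complement has probability smaller than every power of $1/n$ (of $1/N$ in Section \ref{s:she}). The simple random walk has transition probabilities $p_m(x)$ and rate function $\mathcal J(b)=\sup_\theta(\theta b-\log\cosh\theta)$.

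\section{The dual walk and moment estimates}\label{s:mom}

Let $\sP_{s,t}(u,v)=\sP^\omega_{s,u}(R(t)=v)$ and $\sP^*_{s,t}(u,v)=\sK_{s,t}(u,v)-\sK_{s,t}(u-2,v)$. Conditioning on the first step gives
\[
\sP^*_{s,t}(u,v)=\omega_{s,u}\sP^*_{s+1,t}(u+1,v)+(1-\omega_{s,u-2})\sP^*_{s+1,t}(u-1,v).
\]
Thus $\sP^*_{s,t}(\cdot,v)$ is the law of a walk run backwards from $(t,v)$, which moves from $(r+1,y)$ to $(r,y-1)$ with probability $\omega_{r,y-1}$ and to $(r,y+1)$ otherwise. This is the usual dual walk; see \cite{SSS}. In particular $\sP^*_{s,t}(u,v)$ is nonnegative and has the same law as $\sP_{s,t}(u,v)$, and $\sK$ is nondecreasing in $u$.

Write $\partial_{r,y}=\partial/\partial\omega_{r,y}$. For $s'\le s\le r<t\le t'$, the Markov property gives
\begin{align}
\sK_{s',t'}(u',v')&=\sum_{u,v}\sP_{s',s}(u',u)\,\sK_{s,t}(u,v)\,\sP^*_{t,t'}(v,v'),\label{split}\\
\partial_{r,y}\sK_{s,t}(u,v)&=\sP_{s,r}(u,y)\,\sP^*_{r+1,t}(y+1,v),\label{deriv}\\
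\sK_{s,t}(u,v)&\ge\sK_{s,r}(u,y)\,\sK_{r,t}(y,v).\label{super}
\end{align}

\begin{lem}\label{l:dom}
For each integer $k\ge2$ there is $a=a(k,\sigma)>0$ such that $\E_\nu[Y^k]\le\E_{\mathrm{Beta}(a,a)}[Y^k]$ for every nonnegative function $Y$ of finitely many weights that is affine in each weight.
\end{lem}

\begin{proof}
We replace one weight at a time, so assume $Y=A\omega+B(1-\omega)$ with $A,B\ge0$. Then
\[
\omega A^k+(1-\omega)B^k-Y^k=k(k-1)(A-B)^2\int_0^1(\omega\wedge t-\omega t)\,(At+B(1-t))^{k-2}dt .
\]
Since $\omega(1-\omega)t(1-t)\le\omega\wedge t-\omega t\le\omega(1-\omega)$, the right side is comparable to $\omega(1-\omega)(A-B)^2(A+B)^{k-2}$, with constants depending only on $k$. The mean of $\omega(1-\omega)$ is $\frac14-\sigma^2>0$ under $\nu$, and it tends to $0$ under $\mathrm{Beta}(a,a)$ as $a\to0$. Both laws have mean $1/2$, so the claim holds for small $a$.
\end{proof}

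\begin{prop}\label{p:mom}
Fix $k\ge1$. For all $0\le\theta\le1/2$, $m\ge0$ and $x$,
\[
\frac{e^{\theta x}}{(\cosh\theta)^m}\,\|\sP_{0,m}(0,x)\|_k\le\frac C{\sqrt{m+1}}\exp\Big(Cm\theta^4-c\frac{(x-m\tanh\theta)^2}{m+1}\Big).
\]
The same bound holds for $\sP^*$.
\end{prop}

\begin{proof}
We may assume that $k\ge2$ is an integer, $m\ge1$ and $|x|\le m$. By Lemma \ref{l:dom} we may take $\nu=\mathrm{Beta}(a,a)$. The moment formula \cite[Proposition 1.11]{BC} states that for $j_1\ge\dots\ge j_k\ge0$,
\[
\E\prod_{i=1}^k\sK_{0,t}(v-t+2j_i,v)=\oint\cdots\oint\prod_{i<l}\frac{z_i-z_l}{z_i-z_l-1}\prod_{i=1}^kw_i^{j_i+1}\Big(\frac{1+w_i}{2w_i}\Big)^t\frac{dz_i}{2\pi\mathrm i\,(2a+z_i)} ,
\]
where $w_i=(2a+z_i)/z_i$. All contours surround $0$ but not $-2a$, and for $i<l$ the $i$th contour surrounds the $l$th one shifted by $1$. If $j_k=-1$, both sides vanish. For \emph{distinct} $j_i\ge0$ we may therefore take differences in each $j_i$. This expresses $\E\prod_i\sP^*_{0,t}(v-t+2j_i,v)$ as the same integral, with $w_i^{j_i+1}dz_i/(2a+z_i)$ replaced by $-w_i^{j_i}dw_i/w_i$.

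Fix $\vartheta\in(0,1]$. As contours, take the circles $|w_i|=e^{2\vartheta_i}$ with rightmost points $z_i=2a/(e^{2\vartheta}-1)+2(k-i)$. Then $0\le\vartheta-\vartheta_i\le C\vartheta^2$. These circles are properly nested and $|z_i-z_l-1|\ge1$ on them, so each cross factor has modulus at most $2$. For $w=e^{2\vartheta_i+\mathrm i\varphi}$,
\[
\Big|w^j\Big(\frac{1+w}{2w}\Big)^t\Big|=e^{-\vartheta_i(t-2j)}\big(\cosh^2\vartheta_i-\sin^2(\varphi/2)\big)^{t/2}.
\]
The integral of this over $\varphi$ is at most $Ct^{-1/2}e^{-\vartheta_i(t-2j)}(\cosh\vartheta_i)^t$.

With annealed probability at least $c$, a group of $k$ dual walkers at one site spreads to $k$ distinct sites in $k-1$ steps. Taking $t=m+k-1$, we conclude that
\[
\|\sP_{0,m}(0,x)\|_k=\|\sP^*_{0,m}(0,x)\|_k\le Cm^{-1/2}\max_{|\vartheta'-\vartheta|\le C\vartheta^2}e^{-\vartheta'x}(\cosh\vartheta')^m .
\]
By reflection and continuity, this holds for all $|\vartheta|\le1$.

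Put $\zeta=x-m\tanh\theta$ and $\vartheta=\theta+c_0\zeta/m$ with $c_0$ small. Then $\Delta=\vartheta'-\theta$ equals $c_0\zeta/m+O(\theta^2+c_0^2\zeta^2/m^2)$. Since $(\log\cosh)''\le1$,
\[
e^{-\vartheta'x}(\cosh\vartheta')^m\le e^{-\theta x}(\cosh\theta)^m\exp\big(-\Delta\zeta+m\Delta^2/2\big).
\]
As $|\zeta|\le2m$, the last exponent is at most $-c_0\zeta^2/(2m)+Cm\theta^4$.
\end{proof}

\section{Influences and a comparison theorem}\label{s:comp}

In this section $\lambda=x/n\in[n^{-1/4},n^{-\delta}]$ and $\sK=\sK_{0,n}(0,x)$. The \emph{influence} of the site $(r,y)$ is $D_{r,y}=\partial_{r,y}\sK/\sK$.

\begin{prop}\label{p:infl}
Fix $p\ge1$ and $0<\e<\delta/4$, and put $\ell=\lfloor\lambda^{-4}n^{-\e}\rfloor$. With overwhelming probability, $\sK>0$ and for all $0\le r<n$,
\[
\Big(\sum_yD_{r,y}^p\Big)^{1/p}\le2n^\e\lambda\,\min(r+1,n-r,\ell)^{-\frac{p-1}{2p}} .
\]
\end{prop}

\begin{proof}
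All lattice points below lie in $[0,n]\times[-3n,3n]$, so union bounds cost only a power of $n$. The \emph{slope} of $(u,v)$ on $[s,t]$ is $b=(v-u)/(t-s)$.

\step{Step 1. Short intervals.}
Suppose $m=t-s\in[\ell,2\ell]$ and $b\in[\lambda/3,3\lambda]$. Tilt the simple random walk by $\theta=\operatorname{artanh}b$. Since $1/\lambda\le\sqrt m$, the local limit theorem gives
\begin{equation}\label{Kbar}
\bar\sK:=\E\sK_{s,t}(u,v)\ge\frac{c}{\lambda\sqrt m}\,e^{-m\mathcal J(b)} .
\end{equation}
Let $d=\min(r-s+1,t-r)$. By \eqref{deriv} and Proposition \ref{p:mom}, for every $k$,
\begin{equation}\label{dK}
\|\partial_{r,y}\sK_{s,t}(u,v)\|_k\le C\bar\sK\,\lambda d^{-1/2}\exp\big(-c(y-u-b(r-s))^2/d\big).
\end{equation}
Reveal the weights one at a time. The Burkholder and Minkowski inequalities give
\[
\|\sK_{s,t}(u,v)-\bar\sK\|_k^2\le C\sum_{r,y}\|\partial_{r,y}\sK_{s,t}(u,v)\|_k^2\le C\bar\sK^2\lambda^2\sqrt m\le C\bar\sK^2n^{-\e/2}.
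\]
Hence, with overwhelming probability, for all such $s,t,u,v$ and all $r\in[s,t)$,
\begin{equation}\label{good1}
\sK_{s,t}(u,v)\ge\tfrac12\bar\sK,\qquad\|\partial_{r,\cdot}\log\sK_{s,t}(u,v)\|_{\ell^p}\le n^\e\lambda d^{-\frac{p-1}{2p}} .
\end{equation}
By Markov's inequality we also have, with overwhelming probability and for all arguments,
\begin{equation}\label{good2}
\sP_{s,t}(u,v),\ \sP^*_{s,t}(u,v)\le e^{n^\e}p_{t-s}(v-u).
\end{equation}
The rest of the proof is deterministic, given \eqref{good1} and \eqref{good2}.

\step{Step 2. A lower bound on long intervals.}
Suppose $m=t-s\ge\ell$ and $b\in[\lambda/2,2\lambda]$. Cut $[s,t]$ into pieces with lengths in $[\ell,2\ell]$, and choose lattice points within distance $1$ of the segment from $(s,u)$ to $(t,v)$. Then \eqref{super}, \eqref{Kbar} and \eqref{good1} yield
\begin{equation}\label{lower}
\sK_{s,t}(u,v)\ge\exp\big(-m\mathcal J(b)-C(m/\ell)\log n\big).
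\end{equation}
In particular $\sK>0$.

\step{Step 3. Doubling.}
Fix $r$ and let $[s_j,t_j]=[r-2^j\ell,r+2^j\ell]\cap[0,n]$. Let $j_*\le\log_2n+1$ be the first index for which this is $[0,n]$. Call $(u,v)$ \emph{$j$-admissible} if $|u|\le s_j$, $|v-x|\le n-t_j$, and its slope on $[s_j,t_j]$ is within $(j_*-j)\lambda^{3/2}$ of $\lambda$. For large $n$ all admissible slopes lie in $[\lambda/2,2\lambda]$. Let $M_j$ be the maximum of $\|\partial_{r,\cdot}\log\sK_{s_j,t_j}(u,v)\|_{\ell^p}$ over $j$-admissible pairs. We claim that
\begin{equation}\label{rec}
M_{j+1}\le M_j+e^{-n^\e}.
\end{equation}
This suffices, because $(0,x)$ is $j_*$-admissible and \eqref{good1} bounds $M_0$.

Write $[s,t]=[s_j,t_j]$ and $[s',t']=[s_{j+1},t_{j+1}]$. Their lengths satisfy $\ell\le m\le m'\le2m$. Take a $(j+1)$-admissible pair $(u',v')$ of slope $b$. Differentiate \eqref{split} and divide by $\sK_{s',t'}(u',v')$.

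The nonzero terms whose slope is within $\lambda^{3/2}$ of $b$ are $j$-admissible. They form a combination of the vectors $\partial_{r,\cdot}\log\sK_{s,t}(u,v)$ with nonnegative coefficients of total mass at most $1$. So they contribute at most $M_j$.

For the other terms, \eqref{deriv} and \eqref{good2} give
\[
\sum_y\partial_{r,y}\sK_{s,t}(u,v)\le e^{2n^\e}p_{m-1}(v-u-1)\le2e^{2n^\e}p_m(v-u).
\]
Before the division, their total $\ell^1$ norm is thus at most $2e^{4n^\e}$ times the probability that a simple random walk goes from $(s',u')$ to $(t',v')$ with an increment over $[s,t]$ that differs from $bm$ by more than $m\lambda^{3/2}$. Tilting to drift $b$ and using Hoeffding's inequality, this probability is at most $2\exp(-m'\mathcal J(b)-m\lambda^3/2)$. By \eqref{lower}, these terms contribute at most
\[
4\exp\big(4n^\e+C(m/\ell)\log n-m\lambda^3/2\big).
\]
Since $\ell\lambda^3\ge\frac12n^{3\e}$, this proves \eqref{rec}.
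\end{proof}

\begin{thm}[Comparison of weight laws]\label{t:comp}
Let $\nu,\nu'$ have mean $1/2$, variance $\sigma^2$, and the same first $k\ge2$ moments. For every $\e>0$ and every bounded $\Phi:[-\infty,\infty)\to\R$ that is smooth on $\R$,
\[
|\E_\nu\Phi(\log\sK)-\E_{\nu'}\Phi(\log\sK)|\le Cn^\e\big(\lambda^{k+1}+n\lambda^{3k+1}\big)\max_{1\le j\le k+1}\|\Phi^{(j)}\|_\infty+Cn^{-1}\|\Phi\|_\infty .
\]
\end{thm}

\begin{proof}
The laws $\nu_s=(1-s)\nu+s\nu'$ all have mean $1/2$ and variance $\sigma^2$, and
\[
\frac d{ds}\E_{\nu_s}\Phi(\log\sK)=\sum_{r,y}\E_{\nu_s}\int\Phi\big(\log\sK|_{\omega_{r,y}=a}\big)\,(\nu'-\nu)(da).
\]
The sum has at most $n^2$ nonzero terms. Apply Proposition \ref{p:infl} with $p=k+1$ and a small $\e'$ in place of $\e$. The exceptional event contributes at most $Cn^{-1}\|\Phi\|_\infty$.

Off that event, all $D_{r,y}$ are at most $1/2$, and $\sK|_{\omega_{r,y}=a}=\sK\cdot(1+(a-\omega_{r,y})D_{r,y})$. The $(k+1)$st derivative in $a$ of the integrand is then at most $CD_{r,y}^{k+1}\max_{1\le j\le k+1}\|\Phi^{(j)}\|_\infty$ on $[0,1]$. The measure $\nu'-\nu$ annihilates polynomials of degree $k$, so the integral obeys the same bound. Finally,
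\[
\sum_{r,y}D_{r,y}^{k+1}\le Cn^{(k+1)\e'}\lambda^{k+1}\big(\log n+n\ell^{-k/2}\big)\le Cn^\e\big(\lambda^{k+1}+n\lambda^{3k+1}\big).\qedhere
\]
\end{proof}

\section{The Beta walk at small velocities}\label{s:beta}

In this section $\nu=\mathrm{Beta}(\alpha,\alpha)$, $\sK=\sK_{0,n}(0,x)$ and $n_\pm=(n\pm x)/2$. Define
\[
G(v)=n_-\log\Gamma(v)+n_+\log\Gamma(v+2\alpha)-n\log\Gamma(v+\alpha),\qquad g(v)=\Gamma(v)e^{G(v)},
\]
\[
f(v)=\frac{g(v)}{g(v+1)}=\frac{(v+\alpha)^n}{v^{n_-+1}(v+2\alpha)^{n_+}},\qquad f_j(v)=f(v)f(v+1)\cdots f(v+j-1).
\]
Fredholm determinants are defined by their series, with the measure $dv/(2\pi\mathrm i)$. We use \cite[Theorem 1.13]{BC}. After closing the Mellin--Barnes contour there to the right, it reads
\begin{equation}\label{BC}
\E e^{u\sK}=\det(I+\cK_0)_{\cC_0},\qquad\cK_0(v,v')=\sum_{j\ge1}\frac{u^jf_j(v)}{v+j-v'},
\end{equation}
where $\cC_0$ is a small positively oriented circle around $0$. Since $f(v)\sim1/v$, both sides are entire in $u$.

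\subsection{Enlarging the contour}
Let $\mathbb H=\{\Re v>-2\alpha\}$. Let $\cC\subset\mathbb H$ be a positively oriented circle surrounding $0$, with real center $c_0$ and radius $\rho>1$. The arc $\cC^+=\cC\cap\{\Re v>c_0-\frac12\}$ consists of the points $v$ for which $v+1$ lies outside $\cC$.

\begin{prop}\label{p:large}
For all $u\in\mathbb C$ we have $\E e^{u\sK}=\det(I+\cK)_\cC$, where
\[
\cK(v,v')=\frac{uf(v)}{v+1-v'}+\mathbf 1_{\cC^+}(v)\sum_{j\ge2}\frac{u^jf_j(v)}{v+j-v'} .
\]
\end{prop}

\begin{proof}
\step{Step 1. Smooth cutoffs.}
We work with formal series $\sum_ju^ja_jS^j$, where $a_j\in C^\infty(\mathbb H)$ and the shift $S$ obeys $Sa=a(\cdot+1)S$. The operator $\db$ acts on the coefficients and is a derivation. For $X_i=a_iS^{j_i}$ with $j_i\ge1$ and $a_i\in C_c^\infty(\mathbb H)$, set
\[
\langle X_1,\dots,X_m\rangle=\int\prod_{i=1}^m\frac{a_i(v_i)}{v_i+j_i-v_{i+1}}\,\frac{d^2v_i}\pi,\qquad v_{m+1}=v_1,
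\]
and extend multilinearly. The denominators sum to at least $m$, so one of them has modulus at least $1$. The others can be integrated in succession, and the integral converges absolutely. The bracket is cyclically symmetric.

For $y\in C_c^\infty(\mathbb H)$, partial fractions and the Cauchy--Pompeiu formula give
\[
\int\frac{\db y(v)}{(p-v)(v+j-q)}\,\frac{d^2v}\pi=\frac{y(p)-y(q-j)}{p+j-q}.
\]
Let $A,Y$ be series with compactly supported coefficients and no $S^0$ term, and write $A^{[m]}$ for $m$ copies of $A$. Integrating out the variable of $\db Y$, we obtain
\begin{equation}\label{ward}
\langle\db Y\rangle=0,\qquad\langle A^{[m]},\db Y\rangle=\langle A^{[m-1]},AY-YA\rangle\quad(m\ge1).
\end{equation}

Take $\kappa\in C_c^\infty(\mathbb H)$ equal to $1$ near $0$. Put $U=1-u(1-\kappa)fS$ and $A=-(\db U)U^{-1}$. The coefficient of $u^jS^j$ in $A$ is
\begin{equation}\label{coef}
-\db\kappa(v)\,f_j(v)\prod_{i=1}^{j-1}(1-\kappa(v+i)).
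\end{equation}
We claim that the formal series $L(\kappa)=\sum_{m\ge1}(-1)^{m-1}m^{-1}\langle A^{[m]}\rangle$ does not depend on $\kappa$. Interpolate linearly between two cutoffs, and denote the derivative by a dot. The series $Y=-\dot UU^{-1}$ has compactly supported coefficients, and $\dot A=\db Y+AY-YA$. Therefore
\[
\dot L=\sum_{m\ge0}(-1)^m\langle A^{[m]},\db Y\rangle+\sum_{m\ge0}(-1)^m\langle A^{[m]},AY-YA\rangle ,
\]
which vanishes by \eqref{ward}.

\step{Step 2. Sharp cutoffs.}
If $\kappa$ is radial and decreasing, then $-\pi^{-1}\db\kappa\,d^2v$ is an average of the measures $dv/(2\pi\mathrm i)$ over concentric circles. For a cutoff supported near $0$, the product in \eqref{coef} equals $1$. In that case $L(\kappa)$ is the expansion of $\log\det(I+\cK_0)$ in traces, which is $\log\E e^{u\sK}$ by \eqref{BC}.

Now let $\kappa$ be radial about $c_0$ and decrease from $1$ to $0$ between the radii $\rho$ and $\rho+\eta$. As $\eta\to0$, the product in \eqref{coef} tends to $\mathbf 1_{\cC^+}$ for $j\ge2$. In those terms $|v+j-v'|$ stays bounded below on the support. For $j=1$, with $v$ and $v'$ on circles $\cC_1$ and $\cC_2$, we use
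\[
|v+1-v'|\ge\operatorname{dist}(v+1,\cC_2)^{1/2}\operatorname{dist}(v'-1,\cC_1)^{1/2}.
\]
The shifted circles cross transversally. Each variable thus carries only inverse square-root singularities, at separated locations, and the integrands are uniformly integrable. Hence $L(\kappa)$ converges coefficientwise to the trace expansion of $\log\det(I+\cK)_\cC$.

On $\cC$ itself, the identity $|v+j-c_0|^2-\rho^2=j(2\Re(v-c_0)+j)$ and the last display show that every denominator in $\cK$ satisfies
\begin{equation}\label{mpm}
\frac1{|v+j-v'|}\le C\rho\,m_+(v)m_-(v'),\qquad m_\pm(v)=1+|2\Re(v-c_0)\pm1|^{-1/2}.
\end{equation}
The function $m_+m_-$ is integrable on $\cC$. By Hadamard's inequality, $\det(I+\cK)_\cC$ is an entire function of $u$. It has the same Taylor series as $\E e^{u\sK}$.
\end{proof}

\subsection{Steepest descent}

\begin{thm}\label{t:beta}
The conclusion of Theorem \ref{t:tw} holds for Beta weights whenever $\lambda\to0$ and $n\lambda^4\to\infty$.
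\end{thm}

\begin{proof}
The general scheme follows \cite{BCF,BC}.

\step{Step 1. The exponent.}
We have $G'=n(\lambda a_1-a_2)$, where
\[
a_1(v)=\tfrac12(\Psi(v+2\alpha)-\Psi(v)),\qquad a_2(v)=\Psi(v+\alpha)-\tfrac12(\Psi(v)+\Psi(v+2\alpha)).
\]
For $\Re v\ge1$, $a_1=\alpha/v+O(|v|^{-2})$ and $a_2=\alpha^2/(2v^2)+O(|v|^{-3})$. On $(0,\infty)$ we have $a_2>0$, and $G'\to-\infty$ at $0$. So the supremum in \eqref{tauI} is attained at a point $v_0\sim\alpha/\lambda$, where $G'(v_0)=nI(\lambda)$ and $G''(v_0)=0$. In the variable $q=\alpha/(v+\alpha-\frac12)$, the asymptotic series of $\Psi$ gives
\begin{align*}
a_1&=q+(\tfrac13-\tfrac{\gamma^4}{12})q^3+(\tfrac15-\tfrac{\gamma^4}6+\tfrac{7\gamma^8}{240})q^5+O(q^7),\\
a_2&=\tfrac12q^2+(\tfrac14-\tfrac{\gamma^4}8)q^4+(\tfrac16-\tfrac{5\gamma^4}{24}+\tfrac{7\gamma^8}{96})q^6+O(q^8).
\end{align*}
Maximizing $\lambda a_1-a_2$ yields \eqref{Ibar}.

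Define $\varphi_n$ by $G(v)-G(v_0)-G'(v_0)(v-v_0)=-(\tau v_0)^3\varphi_n(v/v_0)$. It has a triple zero at $1$, with real Taylor coefficients. For $\Re w\ge1/4$,
\[
\varphi_n'(w)=b_0-2b_1w^{-1}+b_2w^{-2}+O(\lambda|w|^{-2}),
\]
with real numbers $b_i\to1$. Thus $\varphi_n$ converges locally uniformly to
\[
\varphi(w)=w-w^{-1}-2\log w,\qquad\varphi'(w)=(1-w^{-1})^2,
\]
and $\Re\varphi_n=\Re\varphi+o(1+|\log|w||)$ on the strip $1/4\le\Re w\le2$. For $w=1+\zeta+\mathrm i\eta$ near $1$,
\begin{equation}\label{taylor}
\Re\varphi_n(w)=-(1+o(1))\zeta\eta^2-(\tfrac12+o(1))\eta^4+O(|\zeta|^3+\zeta^2\eta^2+|\eta|^5).
\end{equation}

We need three facts about $\varphi$.
\begin{enumerate}
\item[(i)] $\Re\varphi(1+\mathrm i\eta)=\eta^2/(1+\eta^2)-\log(1+\eta^2)$ is negative for $\eta\ne0$ and decreases in $|\eta|$.
\item[(ii)] Since $\varphi(1/w)=-\varphi(w)$, we have $\Re\varphi>0$ on the circle $|w-\frac12|=\frac12$ away from $0$ and $1$.
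\item[(iii)] If $w$ is on or outside this circle, with $\frac12\le\Re w\le1$ and $0<|\Im w|\le\frac12$, then $\Re\varphi'(w)<0$. Indeed, $|w|^2(1-w^{-1})$ has imaginary part $\Im w$, and its real part lies in $[0,(\Im w)^2]$.
\end{enumerate}

\step{Step 2. Contours.}
Fix $y\in\R$ and set $u=-v_0\exp(nI(\lambda)-\tau y)$. Put
\[
H(v)=-(\tau v_0)^3\varphi_n(v/v_0)+\log\frac{\Gamma(v)v_0^{-v}}{\Gamma(v_0)v_0^{-v_0}}+\tau y(v-v_0),
\]
so that $|u|^{z-v}g(v)/g(z)=e^{H(v)-H(z)}$. For $\Re v\ge v_0/4$, the middle term has derivative $O((1+|v-v_0|)/v_0)$.

Let $\cC$ be the circle through $v_0-1/\tau$ on which $|v+2\alpha|/|v|$ is constant. Its leftmost point tends to $-\alpha$. In the variable $w=v/v_0$ it tends to $|w-\frac12|=\frac12$, and $\cC^+$ tends to the right half of that circle. We claim that
\begin{align}
\Re H(v)&\le C-c\tau^2|v-v_0|^2&&\text{for }v\in\cC^+,\label{h1}\\
\Re H(z)&\ge-C+c\tau^2|z-v_0|^2&&\text{for }\Re z\in\{v_0+\tfrac1\tau,v_0+\tfrac3\tau\},\ |\Im z|\le v_0,\label{h2}\\
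\Re H(z)&\ge c(\tau v_0)^3-\tfrac\pi2|\Im z|&&\text{on the rest of these two lines},\label{h3}\\
\Re H'(v+s)&\ge c\tau^3v_0&&\text{for }v\in\cC^+,\ \Re v\le v_0-\tfrac12,\ 0\le s\le v_0+\tfrac3\tau-\Re v.\label{h4}
\end{align}

Put $\delta_n=1/(\tau v_0)$, and first suppose that $|\eta|$ is below a small constant. On $\cC^+$ we have $\delta_n+(1-o(1))\eta^2\le-\zeta\le\delta_n+C\eta^2$. So \eqref{taylor} gives $\Re\varphi_n\ge c\delta_n\eta^2-C\delta_n^3$. On the two lines it gives $\Re\varphi_n\le-c\delta_n\eta^2+C\delta_n^3$. On the segments in \eqref{h4} we have $\eta^2\ge c/v_0$ and $|\zeta|\le C(\delta_n+\eta^2)$, so $\Re\varphi_n'\le-c\eta^2$. For larger $|\eta|$, the corresponding bounds follow from (i)--(iii).

The last two terms of $H$ are absorbed in \eqref{h1}, \eqref{h2} and \eqref{h4}. For \eqref{h3} we use $|\Gamma(z)|\ge\Gamma(\Re z)e^{-\pi|\Im z|/2}$, which holds for $\Re z\ge1/2$. This proves the claim.

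\step{Step 3. The kernel.}
For $v\in\cC^+$, let $\mathfrak z(v)=v_0+1/\tau$ if this number is at distance at least $1/\tau$ from $\Re v+\Z$. Otherwise let $\mathfrak z(v)=v_0+3/\tau$, which then has this property. Closing the contour to the right shows that
\[
\cK(v,v')=\sum_{\substack{j\ge1\\ \Re v+j<\mathfrak z(v)}}\frac{(-1)^je^{H(v)-H(v+j)}}{v+j-v'}-\frac1{2\pi\mathrm i}\int_{\Re z=\mathfrak z(v)}\frac{\pi\,e^{H(v)-H(z)}}{\sin\pi(z-v)}\,\frac{dz}{z-v'} .
\]
In the integral, $|z-v'|\ge2/\tau$ and $|\sin\pi(z-v)|\ge c\tau^{-1}e^{\pi|\Im(z-v)|}$. By \eqref{h1}--\eqref{h3}, it is at most $C\tau e^{-c\tau^2|v-v_0|^2}$ in modulus. The sum has at most $Cv_0$ terms, and by \eqref{h4} each numerator is at most $e^{-c\tau^3v_0}$.

In particular $|uf|\le e^{-c\tau^3v_0}$ at the endpoints of $\cC^+$. With $W=(v+2\alpha)/v$, we have $|vf(v)|=|W|^{n_-}|(1+W)/(2W)|^n$. This decreases along $\cC$ from right to left, because $|W|$ is constant there. Hence $|uf|\le Cv_0e^{-c\tau^3v_0}$ on $\cC\setminus\cC^+$. Together with \eqref{mpm}, these bounds give
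\[
|\cK(v,v')|\le C\Big(\tau e^{-c\tau^2|v-v_0|^2}+v_0^2e^{-c\tau^3v_0}m_+(v)\Big)m_-(v')\qquad(v,v'\in\cC).
\]
Setting $v'=v$ on the right gives a function with bounded integral. Its mass outside $|v-v_0|\le B/\tau$ tends to $0$ as $n\to\infty$ and then $B\to\infty$. By Hadamard's inequality, we may pass to the limit term by term in the Fredholm series after the change of variables $v\mapsto v_0+v/\tau$.

The limiting kernel, on the line $-1+\mathrm i\R$, is
\[
-\frac1{2\pi\mathrm i}\int_{1+\mathrm i\R}\frac{e^{z^3/3-v^3/3-y(z-v)}}{(z-v)(z-v')}\,dz .
\]
Write $e^{-y(z-v)}/(z-v)=\int_y^\infty e^{-r(z-v)}dr$ and use $\det(I-AB)=\det(I-BA)$. The limiting determinant becomes that of the Airy kernel on $L^2(y,\infty)$, which is $F_{\rm GUE}(y)$.

By Proposition \ref{p:large}, the variable $X_n=(\log\sK+nI(\lambda)+\log v_0)/\tau$ satisfies $\E\exp(-e^{\tau(X_n-y)})\to F_{\rm GUE}(y)$ for every $y$. Since $\tau\to\infty$, this implies $X_n\stackrel d\to\chi$. Finally, $\log v_0=\log(1/\lambda)+O(1)$.
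\end{proof}

\section{Comparison with the SHE over long times}\label{s:she}

We use the following properties of $\cU$. It is continuous and strictly positive, it satisfies the Chapman--Kolmogorov identity, and for $x'>x$ the ratio $\cU(s,x';t,y)/\cU(s,x;t,y)$ is nondecreasing in $y$ \cite{AJRS}. Moreover, let $B$ be an independent two-sided Brownian motion and let $V\in\R$. Then $x\mapsto\log\cU(s,x;t,e^{\gamma B(y)+Vy})$ has the increments of $\gamma B(x)+Vx$ in law \cite{BG,JRS}.

\subsection{Regularity uniformly in time}
The next lemma is a variant of the familiar comparison with stationary solutions; compare \cite{BQS}.

\begin{lem}\label{l:reg}
Let $g(x)=\cU(s,x;t,e^\psi)$, where $\psi$ is $M$-Lipschitz. For $0<d\le1$ and $a>0$, uniformly in $s\le t$ and $x$,
\[
\mathbb P\big(|\log g(x+d)-\log g(x)|>a\sqrt d\big)\le Ce^{-ca^2}.
\]
\end{lem}

\begin{proof}
We may assume $s<t$. Let $r(y)=\cU(s,x+d;t,y)/\cU(s,x;t,y)$, and let $\mu$ be the probability measure proportional to $\cU(s,x;t,y)e^{\psi(y)}dy$. Then $\bar r:=g(x+d)/g(x)=\int r\,d\mu$. Choose $y_0$ with $r(y_0)=\bar r$. Put $V=M+d^{-1/2}$ and $F(y)=\gamma B(y)+Vy-\psi(y)$.

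Given the noise, with probability at least $c_1=(1-e^{-2/\gamma^2})^2$ we have $F\ge F(y_0)-\sqrt d$ to the right of $y_0$ and $F\le F(y_0)+\sqrt d$ to the left. On this event, $F$ is within $\sqrt d$ of a function $\tilde F$ with $(r-\bar r)(\tilde F-F(y_0))\ge0$. Then $\int(r-\bar r)e^{\tilde F}d\mu\ge0$, and so
\[
\log\frac{\int re^Fd\mu}{\int e^Fd\mu}\ge\log\bar r-2\sqrt d .
\]
By stationarity, the left side is normal with mean $Vd$ and variance $\gamma^2d$. Hence $c_1\mathbb P(\log\bar r>a\sqrt d)\le Ce^{-ca^2}$. The other tail follows by reflection.
\end{proof}

\subsection{Matching moments on one block}
Fix $\beta\in(0,1/2)$. Let $h\le1/4$, $\kappa\le1$, $0<\theta\le\kappa\sqrt h$, and let $\ell\le h^{-2}$ be an integer. We record the position of the walk as $h(R(r)-\theta r)$. For $x\in2h\Z$, define
\[
\mathsf Zg(x)=\mathsf E^\omega_{0,x/h}\big[e^{\theta(R(\ell)-R(0))}(\cosh\theta)^{-\ell}g\big(h(R(\ell)-\theta\ell)\big)\big].
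\]
Let $\mathcal Zg(x)$ be $\cU(0,x;\ell h^2,g)$ for the equation with squared noise coefficient $\varrho=\gamma^2\theta^2/h$. Call $g>0$ \emph{$\kappa$-regular at $x$} if
\[
|\log g(y)-\log g(y')|\le\kappa(1+|y-x|)^{1/2}|y-y'|^\beta\qquad\text{whenever }|y-y'|\le1 .
\]

\begin{prop}\label{p:block}
For $1\le i\le k$, let $g_i$ be $\kappa$-regular at $x_i\in2h\Z$, with $g_i(x_i)=1$. Then, with constants depending only on $k,p,\beta,\sigma$,
\begin{align}
\|\mathsf Zg_i(x_i)-1\|_p+\|\mathcal Zg_i(x_i)-1\|_p&\le C\kappa h^{\beta-1/2},\label{small}\\
\Big|\E\prod_{i=1}^k\mathsf Zg_i(x_i)-\E\prod_{i=1}^k\mathcal Zg_i(x_i)\Big|&\le Ch^\beta.\label{match}
\end{align}
\end{prop}

\begin{proof}
We write $\w$ for a weight $\exp(C(1+|\by-\bx|)^{3/2})$, where $C$ may change. Let $Z_r(x,y)$ be the kernel of the first $r$ steps of $\mathsf Z$. An up step has weight $(1+\tanh\theta)\omega$ and a down step has weight $(1-\tanh\theta)(1-\omega)$. By Proposition \ref{p:mom}, for $r\le\ell$,
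\begin{equation}\label{gauss}
\|Z_r(x,y)\|_p\le\frac C{\sqrt{r+1}}\exp\Big(-\frac{c(y-x)^2}{(r+1)h^2}\Big).
\end{equation}

\step{Step 1. Proof of \eqref{small}.}
Drop the index $i$, and let $Q=\E Z_1$. Since $|g-1|\le\kappa\w$, we have $|Q^\ell g(x)-1|\le C\kappa$. Telescoping in time writes $\mathsf Zg(x)-Q^\ell g(x)$ as the martingale sum
\[
\sum_{r<\ell}\sum_yZ_r(x,y)\big(\omega-\tfrac12\big)\big[(1+\tanh\theta)Q^{\ell-r-1}g(y^+)-(1-\tanh\theta)Q^{\ell-r-1}g(y^-)\big].
\]
Here $y^\pm=y+h(\pm1-\theta)$, and $\omega$ is the weight at the site in question. The bracket is at most $C(\theta+\kappa h^\beta)\w\le C\kappa h^\beta\w$ in modulus. By Burkholder's inequality and \eqref{gauss}, the squared $L^p$ norm of the sum is at most $C\kappa^2h^{2\beta}\sqrt\ell$.

For $\mathcal Z$, the same argument applies to the mild equation and gives the bound $C(\kappa+\sqrt\varrho)\le C\kappa$. It uses the standard fact that, for bounded times, the $L^p$ norm of the fundamental solution is at most a constant times the heat kernel.

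\step{Step 2. Regularity of the continuum moments.}
For $s\le2$, let $F(s,\by)$ be the joint moment in \eqref{match} for the SHE, with starting points $\by$ and duration $s$. By \cite{BeCa},
\[
F(s,\by)=\mathbf E_\by\Big[\prod_ig_i(B^i_s)\exp\Big(\varrho\sum_{i<j}\int_0^s\delta_0(B^i_t-B^j_t)dt\Big)\Big]
\]
for independent Brownian motions $B^i$. This gives $F\le\w$ and
\begin{equation}\label{osc}
|F(s,\by')-F(0,\by)|\le\w\cdot(\sqrt s+|\by'-\by|)^\beta\qquad\text{for }|\by'-\by|\le C .
\end{equation}

Put $V(\by)=\frac\varrho2\sum_{i<j}|y_i-y_j|$, so that $\frac12\Delta V=\varrho\sum_{i<j}\delta_0(y_i-y_j)$. For a fixed base point $\by$, the function $\tilde F=e^{V-V(\by)}F$ solves
\[
\partial_s\tilde F=\tfrac12\Delta\tilde F-\nabla V\cdot\nabla\tilde F+\tfrac12|\nabla V|^2\tilde F .
\]
The coefficients are bounded. (To justify the equation, mollify $|\cdot|$; the estimates below are uniform in the mollification.)

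Apply the interior $W^{2,1}_p$ estimate \cite[Chapter VII]{Lie} and the parabolic Sobolev embedding to $\tilde F-\tilde F(s,\by)$, on the cylinder of radius $\sqrt s/2$ centered at $(s,\by)$, where $s\le1$. On this cylinder the function is $O(\w s^{\beta/2})$ by \eqref{osc}. Set $\Lambda=\w s^{\beta/2-3/4}$. We obtain a vector $\mathbf p$ with $|\mathbf p|\le C\Lambda$ such that
\begin{equation}\label{expand}
F(s',\by')=F(s,\by)\big[1-V(\by')+V(\by)\big]+\mathbf p\cdot(\by'-\by)+O(\Lambda r^{3/2})
\end{equation}
whenever $r=|s'-s|^{1/2}+|\by'-\by|\le\sqrt s/4$.

Let $d=\min(\sqrt s,\min_{i<j}|y_i-y_j|)$. Within distance $d/4$ of $(s,\by)$, the function $V$ is affine and $F$ solves the heat equation. By \eqref{expand} and interior estimates for the heat equation, within distance $d/8$ we have
\begin{equation}\label{interior}
|\nabla F|\le C\Lambda,\qquad|\nabla^jF|\le C\Lambda d^{3/2-j}\quad(j=2,3,4).
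\end{equation}

\step{Step 3. The one-step error.}
Let $\cA(\by,\by')=\E\prod_iZ_1(y_i,y_i')$. For $s=qh^2$ with $0\le q<\ell$, and for $\by$ with all gaps in $2h\Z$, put
\[
\mathcal E_q(\by)=\cA F(s,\cdot)(\by)-F(s+h^2,\by).
\]
We claim that
\begin{equation}\label{onestep}
|\mathcal E_q(\by)|\le\w\,h^\beta(q+1)^{\beta/2-3/4}\big[h+(1+d/h)^{-2}\big].
\end{equation}
For bounded $q$ this follows from \eqref{osc} and $\cA1=1+O(h)$. So assume that $q$ exceeds a large constant. Note that $\Lambda h^{3/2}=\w h^\beta q^{\beta/2-3/4}$.

Suppose first that $d/h$ exceeds a large constant. The particles then take independent steps, whose first three moments are $O(h^{5/2})$, $h^2+O(h^3)$ and $O(h^{7/2})$. By Taylor's formula, the heat equation and \eqref{interior},
\[
|\mathcal E_q|\le C\Lambda\big(h^{5/2}+h^3d^{-1/2}+h^{7/2}d^{-3/2}+h^4d^{-5/2}\big)\le C\Lambda h^{3/2}\big(h+(h/d)^2\big).
\]

Suppose next that $d/h$ is bounded. Let $\Pi\ge0$ be the number of pairs $i<j$ with $y_i=y_j$. A site holding $m$ particles contributes the factor $\E(1+(2\omega-1)\tanh\theta)^m$ to $\cA1$. Therefore
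\[
\cA1=1+4\sigma^2\theta^2\Pi+O(\theta^3).
\]
The kernel $\cA$ differs from the untilted annealed transition probabilities by a factor $1+O(\theta)$. Under the latter, each particle has mean displacement $-\theta h$. Particles at different sites cannot cross in one step, so their mean distance does not change. A coinciding pair separates to distance $2h$ with probability $(1-4\sigma^2)/2$. Hence
\[
\cA(\cdot-\by)(\by)=O(\theta h),\qquad\cA(V-V(\by))(\by)=\tfrac12\varrho h(1-4\sigma^2)\Pi+O(\theta h).
\]
By the definition of $\gamma$, we have $\frac12\varrho h(1-4\sigma^2)=4\sigma^2\theta^2$. When we apply $\cA$ to \eqref{expand}, the two terms containing $\Pi$ cancel. Since $\theta^3+\theta h\le2h^{3/2}$, we get $|\mathcal E_q|\le C\Lambda h^{3/2}$. This proves \eqref{onestep}.

\step{Step 4. Summation.}
The difference in \eqref{match} equals $\sum_{r<\ell}\cA^r\mathcal E_{\ell-r-1}(\bx)$. By \eqref{gauss} and H\"older's inequality,
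\[
\cA^r\w(\bx)\le C,\qquad\cA^r\big[\w\cdot(1+|y_i-y_j|/h)^{-2}\big](\bx)\le C(r+1)^{-1/2}.
\]
So the difference is at most
\[
Ch^\beta\sum_{r+q=\ell-1}(q+1)^{\beta/2-3/4}\big[h+(r+1)^{-1/2}+(q+1)^{-1}\big].
\]
The sum is bounded, because $\beta/2-3/4<-1/2$ and $h\le\ell^{-1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:she}}
We may assume that $\e<1/100$ and that $N$ is large. Put $\beta=1/2-\e$ and $\delta=N^{-10\e}$. Choose a partition of $[\min_is_i,\max_it_i]$ by points of $N^{-1}\Z$ that includes all $s_i$ and $t_i$, has mesh at most $\delta$, and has at most $C(1+T)/\delta$ blocks.

Take the white noise independent of $\omega$. For a partition point $r\in[s_i,t_i]$, define
\[
Y_i(r)=\mathscr U_N(s_i,x_i;r,g_{i,r}),\qquad g_{i,r}=\cU(r,\cdot\,;t_i,\phi_i).
\]
Extend $Y_i$ as a constant to the left of $s_i$ and to the right of $t_i$. As $r$ increases, $Y_i(r)$ passes from $\cU(s_i,x_i;t_i,\phi_i)$ to $\mathscr U_N(s_i,x_i;t_i,\phi_i)$.

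By Lemma \ref{l:reg} and Kolmogorov's criterion, the $\beta$-H\"older seminorm of $\log g_{i,r}$ on $[j-1,j+2]$ has all moments bounded, uniformly in $i,r,j$. With overwhelming probability it is thus at most $N^{\e/4}(1+|j-x_i|)^{\e/4}$ for all $j\in\Z$. The $i$th walk stays within macroscopic distance $2N^{3/2}$ of $x_i$.

Rescale time by $\delta$ and space by $\sqrt\delta$. A block is then in the setting of Proposition \ref{p:block}, with
\[
h=(N\delta)^{-1/2},\qquad\varrho=\gamma^2\sqrt\delta,\qquad\kappa=N^{-\e}.
\]
Since $N^\e\delta^{\beta/2}\le\kappa$, with overwhelming probability $g_{i,r}$ is $\kappa$-regular at every point that the $i$th walk can reach.

Fix a block $[r,r']$. Condition on $\omega$ before time $r$ and on the noise after time $r'$, and suppose that this regularity holds for the functions $g_{i,r'}$. If $[r,r']\not\subset[s_i,t_i]$, then $Y_i(r)=Y_i(r')$ is determined by the conditioning, and we set $Y_i^0=Y_i(r)$ and $W_i=W_i'=1$. Otherwise $Y_i(r)=Y_i^0W_i$ and $Y_i(r')=Y_i^0W_i'$, where
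\[
W_i=\sum_x\pi_i(x)\frac{\mathcal Zg_{i,r'}(x)}{g_{i,r'}(x)},\qquad W_i'=\sum_x\pi_i(x)\frac{\mathsf Zg_{i,r'}(x)}{g_{i,r'}(x)} .
\]
Here $Y_i^0=\mathscr U_N(s_i,x_i;r,g_{i,r'})$ and the probability vector $\pi_i$ are determined by the conditioning.

By Proposition \ref{p:block}, the conditional $L^p$ norms of $W-1$ and $W'-1$ are at most $CN^{-\e/2}$. Their joint moments of each fixed order differ by at most $Ch^\beta\le CN^{-1/4+3\e}$.

Let $J=\lceil10/\e\rceil$ and $\|\Phi\|_*=\max_{1\le j\le J}\|D^j\Phi\|_\infty$. Let $P$ be the Taylor polynomial of degree $J-1$ of $W\mapsto\Phi(\log Y^0+\log W)$ at $W=1$. Its nonconstant coefficients in $W-1$ are at most $C\|\Phi\|_*$, and
\[
|\Phi(\log Y^0+\log W)-P(W)|\le C\|\Phi\|_*|W-1|^J+2\|\Phi\|_\infty\mathbf 1_{\{|W-1|>1/2\}} .
\]
It follows that
\[
|\E\Phi(\log Y(r'))-\E\Phi(\log Y(r))|\le CN^{-1/4+3\e}\|\Phi\|_*+CN^{-5}\|\Phi\|_\infty .
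\]
Summing over the blocks proves the theorem with $13\e$ in place of $\e$. \qed

\section{Results for the quenched tail field}\label{s:tail}

\begin{proof}[Proof of Theorem \ref{t:tw}]
The Beta case is Theorem \ref{t:beta}. In general, apply Theorem \ref{t:comp} with $\nu'=\mathrm{Beta}(\alpha,\alpha)$ and
\[
\Phi(z)=\Phi_0\big((z+nI(\lambda)+\log(1/\lambda))/\tau\big),
\]
where $\Phi_0$ is smooth with compactly supported derivative. The derivatives of $\Phi$ are $O(1/\tau)$, so the two expectations differ by at most $o(1)+Cn^{2/3+\e}\lambda^{3k-1/3}$. If $\lambda\le n^{-2/(9k-1)-\delta}$ and $\e$ is small, this tends to $0$. The hypothesis on moments always holds with $k=2$, and it holds with $k=3$ for symmetric $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dl}]
Put $N=\lambda^{-4}$, $T=n\lambda^4$ and $\mathcal W=\sqrt{2T\tau}$. The assumption $a<9/11$ implies $T^{2/3}N^{-1/4+\e}\to0$ for small $\e$. In particular $n\lambda^6$ and $\lambda^3\sqrt{n\tau}$ are $o(\tau)$. The macroscopic coordinates $(s_n,x_n)$ and $(t_n,y_n)$ of the two lattice points are $(Ts,\mathcal Wx)+o(1)$ and $(Tt,\mathcal Wy)+o(1)$. With $\phi_n(z)=e^{-|z-y_n|}$, define
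\[
\tilde{\mathcal L}_n(x,s;y,t)=\tau^{-1}\big[\log\mathscr U_N(s_n,x_n;t_n,\phi_n)+\gamma^4T(t-s)/24\big].
\]

\step{Step 1. Convergence of $\tilde{\mathcal L}_n$.}
Since $TN^{-1/4+\e}/\tau\to0$, Theorem \ref{t:she} allows us to replace $\mathscr U_N$ by $\cU$ in any finite-dimensional distribution. After Brownian scaling, \cite[Theorem 1.6]{Wu} states that
\[
\tau^{-1}\big[\log\cU(Ts,\mathcal Wx;Tt,\mathcal Wy)+\gamma^4T(t-s)/24\big]\longrightarrow\mathcal L(x,s;y,t)
\]
in law, uniformly on compact sets. The case of flat initial data in \cite[Theorem 1.8]{Wu}, together with time reversal, shows that $\tau^{-1}[\log\cU(s_n,x_n;t_n,1)+\gamma^4T(t-s)/24]$ is tight.

We have $\mathcal W\gg\tau$. For fixed $\eta>0$, the region $|z-y_n|>\eta\mathcal W$ is therefore negligible in $\int\cU(s_n,x_n;t_n,z)\phi_n(z)dz$ compared with the region $|z-y_n|\le1$. Letting $\eta\to0$ and using the continuity of $\mathcal L$, we conclude that $\tilde{\mathcal L}_n\to\mathcal L$ in finite-dimensional distributions.

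\step{Step 2. Removing the test function.}
Let $u,v$ be the two lattice sites and let $m$ be the time between them. Since $\theta=\lambda\ge N^{-1/2}$, we have $\mathbf 1_{\{R\ge v\}}\le e^{\theta(R-v)}e^{-|R-v|/\sqrt N}$. Hence the tail probability is at most $e^{-\theta(v-u)}(\cosh\theta)^m\mathscr U_N(s_n,x_n;t_n,\phi_n)$. Expanding $\log\cosh\theta$ to fourth order gives
\[
\mathcal L_n(x,s;y,t)\le\tilde{\mathcal L}_n(x,s;y,t)+o(1),
\]
with a deterministic error. On the other hand, \eqref{Ibar} gives
\[
mI\Big(\frac{v-u}m\Big)=n(t-s)\Big(\frac{\lambda^2}2+\frac{2+\gamma^4}{24}\lambda^4\Big)+\lambda\sqrt{2n\tau}(y-x)+\tau\frac{(y-x)^2}{t-s}+o(\tau).
\]
As $9/11<15/17$, Theorem \ref{t:tw} shows that $\mathcal L_n(x,s;y,t)$ converges in law to $\mathcal L(x,s;y,t)$.

The two sides of the inequality thus have the same limit law. So the variable $\arctan(\tilde{\mathcal L}_n+o(1))-\arctan\mathcal L_n$ is nonnegative and its mean tends to $0$. It follows that $\tilde{\mathcal L}_n-\mathcal L_n\to0$ in probability at each point, and Step 1 completes the proof.
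\end{proof}

\begin{proof}[Proof of Corollary \ref{c:max}]
Here $n\lambda$ is of order $n^{(1+b)/2}$, and $(1+b)/2\in(3/4,15/17)$. Fix $y\in\R$, and let $x$ be the smallest lattice site at time $n$ with $x>n\lambda+y\tau/\lambda$. Since $n\lambda^8=o(\tau)$, we have $nI(x/n)=\log M+y\tau+o(\tau)$. By Theorem \ref{t:tw}, $\tau^{-1}\log(M\sK_{0,n}(0,x))\stackrel d\to\chi-y$. The annealed probability that all walkers end below $x$ is $\E(1-\sK_{0,n}(0,x))^M$. As $\tau\to\infty$, this converges to $\mathbb P(\chi<y)$.
\end{proof}

\section*{Glossary}
\begin{center}
\begin{tabular}{lll}
\hline
$\cU$, $\mathscr U_N$ & SHE propagator and quenched density field & \eqref{she}, \eqref{field}\\
$\sK$, $\sP$, $\sP^*$ & Tail, forward and dual quenched kernels & Section \ref{s:mom}\\
$\tau$, $I$, $\bar I$ & Fluctuation scale and centering & \eqref{tauI}, \eqref{Ibar}\\
$D_{r,y}$ & Influence of one weight & Section \ref{s:comp}\\
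$\mathsf Z$, $\mathcal Z$ & Discrete and continuum block propagators & Section \ref{s:she}\\
\hline
\end{tabular}
\end{center}

\end{document}
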